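\documentclass[a4paper,10pt]{article}
\usepackage[left=.9in,right=.9in,bottom=1.2in,top=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}
\newcommand{\g}{\mathbf g}
\newcommand{\KK}{\mathbf K}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\FF}{\mathcal F}
\newcommand{\TT}{\mathcal T}
\newcommand{\An}{\mathcal A}
\newcommand{\Sp}{\mathbb S}
\newcommand{\That}{\widehat T}
\newcommand{\Rhat}{\widehat R}
\newcommand{\Lb}{\underline L}
\newcommand{\pr}{\partial}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\De}{\Delta}
\newcommand{\les}{\lesssim}
\newcommand{\Ed}{E_{\mathrm{deg}}}
\newcommand{\Mor}{\mathrm{Mor}}
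\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}

\title{\LARGE\textbf{Energy-Morawetz estimates in Kerr-Newman spacetime\\ up to and including extremality}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove energy boundedness and integrated local energy decay for the scalar wave equation on every Kerr-Newman black hole $a^2+Q^2\le M^2$, including extremal Kerr. No symmetry is imposed on the solution, and the constants are independent of the rotation and of the charge. The estimates bound an energy which degenerates at the horizon, and a Morawetz bulk, by the non-degenerate initial energy of the same order. We also show that on extremal backgrounds with $|a|>M/2$ neither of the two energies is bounded by its own initial value.

The main step is a bound on superradiant amplification which is uniform in the frequency and in the black hole parameters. It follows from two monotonicity properties of the radial equation.
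\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

A stationary black hole of mass $M$, rotation parameter $a$ and charge $Q$, with $a^2+Q^2\le M^2$, is described by the Kerr-Newman metric
\[
\g=-\frac{\De}{|q|^2}(dt-a\sin^2\theta\, d\varphi)^2+\frac{|q|^2}{\De}dr^2+|q|^2d\theta^2+\frac{\sin^2\theta}{|q|^2}\big(a\,dt-(r^2+a^2)d\varphi\big)^2,
\]
where $\De=r^2-2Mr+a^2+Q^2$ and $|q|^2=r^2+a^2\cos^2\theta$. The black hole is \textit{extremal} if $a^2+Q^2=M^2$. The simplest test of its stability is whether solutions to
\[
\square_\g\psi=0
\]
keep a bounded energy and disperse. Giorgi \cite{Giorgi} obtained such energy-Morawetz estimates in physical space, for general solutions on sub-extremal backgrounds with $|a|\ll M$. In this paper we remove every restriction on the parameters.

\begin{theorem*}
Boundedness of the degenerate energy and integrated local energy decay hold for all solutions to the wave equation with finite non-degenerate initial energy, \textbf{in the closed range $a^2+Q^2\le M^2$, with constants independent of $a$ and $Q$}.
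\end{theorem*}

The precise statement is Theorem \ref{thm:main}. Proposition \ref{prop:sharp} shows that the two energies in it cannot be taken to be the same.

\subsubsection*{Previous results}

For slowly rotating Kerr, Andersson-Blue \cite{AB} derived the estimates by commuting with the Carter operator, and \cite{Giorgi} carries their method over to Kerr-Newman. The whole sub-extremal range was treated in frequency space by Dafermos-Rodnianski-Shlapentokh-Rothman \cite{DRSR} in Kerr and by Civin \cite{Civin} in Kerr-Newman. He-Klainerman \cite{HK1,HK2,HK3} have now obtained a physical-space proof in Kerr for all $|a|<M$. These works use the redshift effect \cite{DR} and, for large $a$, a version of Whiting's transformation \cite{Whiting,SR}. Their constants are not controlled in the extremal limit, and the extension to $|a|=M$ is stated as an expectation in \cite{HK3}.

At extremality, Aretakis proved boundedness and decay in Reissner-Nordstr\"om \cite{Ar1} and for axially symmetric solutions in Kerr \cite{Ar2}; see Giorgi-Wan \cite{GW} for a physical-space approach to the latter. For general solutions in extremal Kerr, Teixeira da Costa \cite{TdC} proved mode stability, and Gajic \cite{Gajic} derived azimuthal instabilities and conditional decay statements. Gajic \cite{Gajic2} also obtained integrated estimates for the related model of charged fields in Reissner-Nordstr\"om. The closest result to ours is due to Fang-Giorgi-Wan \cite{FGW}, who proved boundedness and decay without symmetry in extremal Kerr-Newman with $|a|\ll M$. To our knowledge, no boundedness or Morawetz estimate for general solutions was available on rapidly rotating extremal black holes.

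Our proof uses separation of variables, so it extends the range of the estimates in \cite{Giorgi,HK3} but is not a physical-space proof. We do not obtain pointwise decay rates, which \cite{FGW} gives for small $a$, and we do not treat the coupled Einstein-Maxwell perturbations, for which see \cite{HintzKN}.

\subsubsection*{The analysis near extremality}

We prove the estimates on sub-extremal backgrounds with uniform constants and pass to the limit. From \cite{Civin} we use only the finiteness of certain norms. The difficulty lies at the superradiant threshold $k=0$, where $k=(r_+^2+a^2)\om-am$ and $\om,m$ are the time and azimuthal frequencies. There, for large $a$, trapping reaches the horizon in the limit in which the redshift disappears. The argument has four steps.

\begin{enumerate}
\item At superradiant frequencies, the moduli of the two distinguished radial solutions both increase toward the potential barrier. This bounds the amplification factor by $\sinh^{-2}(\pi/16)$, see Theorem \ref{thm:wronskian}.
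\item The radial potential is a quartic polynomial without cubic term. This gives a Morawetz estimate at all frequencies, conditional on the fluxes through the horizon and infinity.
\item The fluxes are controlled by a single Killing current, up to an error of size $|k|^{-1/2}$. The error is integrable, because it multiplies only a source supported in a unit time interval.
\item Energy boundedness follows from the flux bound by a duality argument, without loss of derivatives.
\end{enumerate}

The general scheme of frequency-localized estimates, summed by Plancherel and closed with Killing currents, is that of \cite{DRSR}. Excluding real modes through the sign of $\Re(u'\bar u)$ at an interior point, with no integral transform, is an idea used by Hintz \cite{HintzKdS} in sub-extremal Kerr-de Sitter; we obtain the signs by different arguments, and with uniform constants. A conditional estimate away from trapping, and the reduction of energy boundedness to a local norm of $\pr_\varphi\psi$, also appear in \cite{HK3}.

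\subsubsection*{Structure of the paper}

Section \ref{sec:setup} contains the main statements and the preliminaries. Section \ref{sec:super} proves the bound on superradiance, and Section \ref{sec:freq} the estimates at fixed frequency. In Section \ref{sec:phys} we prove the main theorem, and in Section \ref{sec:sharp} we show that its degeneracy is necessary.

\section{The wave equation in Kerr-Newman spacetime}\label{sec:setup}

In this section we define the norms, state the results and separate the equation. By scaling we set $M=1$. The constants $c,C>0$, and those implicit in $\les$ and $\sim$, \textbf{never depend on $a$, $Q$ or the frequencies}.

\subsection{The manifold and the foliation}

Let $r_\pm=1\pm\sqrt{1-a^2-Q^2}$, and set
\[
x=r-r_+,\qquad \kappa=r_+-r_-,\qquad\text{so that}\quad \De=x(x+\kappa).
\]
The number $\kappa$ is comparable to the surface gravity. For $r\ge r_+$ we have
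\begin{equation}\label{eq:Delta}
x\le\sqrt\De\le r-1=\tfrac12\De'.
\end{equation}
With $T=\pr_t$, $Z=\pr_\varphi$ and $\KK=(r^2+a^2)T+aZ$, the rescaled wave operator is
\[
P:=|q|^2\square_\g=\pr_r\De\pr_r-\De^{-1}\KK^2+\OO,\qquad \OO=\triangle_{\Sp^2}+2aTZ+a^2\sin^2\theta\,T^2 .
\]
The modified Laplacian $\OO$ commutes with $P$, see \cite{Giorgi}.

Fix a cutoff $\zeta(r)\in[0,1]$ equal to $1$ for $r\le3$ and to $0$ for $r\ge4$. Define $\tau,\phi$ by
\[
d\tau=dt+\zeta\Big(\frac{r^2+a^2}{\De}-1\Big)dr,\qquad d\phi=d\varphi+\zeta\frac a\De dr,\qquad (\tau,\phi)=(t,\varphi)\ \text{ for } r\ge4.
\]
In the coordinates $(\tau,r,\theta,\phi)$ the metric is smooth on $\{r\ge1\}$ and depends smoothly on $(a,Q)$. We write $\widetilde\pr_r$ for the radial derivative in these coordinates, and keep $\pr_r$ for the Boyer-Lindquist one. With $h=\zeta+(1-\zeta)(r^2+a^2)/\De$,
\[
|q|^2\g^{-1}(d\tau,d\tau)=\De h^2-2(r^2+a^2)h+a^2\sin^2\theta\le-r^2 .
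\]
Indeed, the expression is convex in $h$, and the bound holds for $h=1$ and for $h=(r^2+a^2)/\De$. The level sets $\Sigma_\tau\subset\{r\ge r_+\}$ of $\tau$ are thus uniformly spacelike. Their boundaries foliate the event horizon $\mathcal H^+=\{r=r_+\}$. We denote by $\MM(\tau_1,\tau_2)$ the region between two of them. Spacetime $L^2$ norms and pairings are taken with respect to $d\tau\,dr\,d\Sp$, where $d\Sp$ is the area element of the unit sphere.

We will use the following vectorfields, all smooth up to the horizon:
\[
\That=\frac{\KK}{r^2+a^2},\qquad \Rhat=\frac{\De}{r^2+a^2}\pr_r,\qquad L=\KK+\De\pr_r,\qquad \Lb=\De^{-1}\KK-\pr_r .
\]
The last two are the principal null directions.

\subsection{The main theorem}

The non-degenerate and the degenerate energy are
\begin{align*}
E[\psi](\tau)&=\int_{\Sigma_\tau}\Big(|T\psi|^2+|\widetilde\pr_r\psi|^2+r^{-2}|\nabla_{\Sp^2}\psi|^2\Big)r^2dr\,d\Sp,\\
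\Ed[\psi](\tau)&=\int_{\Sigma_\tau}\Big(|T\psi|^2+\frac{\De}{r^2}|\widetilde\pr_r\psi|^2+r^{-2}|\nabla_{\Sp^2}\psi|^2\Big)r^2dr\,d\Sp .
\end{align*}
Let $\TT=r^2-3r+2a^2+2Q^2$. The photon region is $\{|\TT|\le2|a|\sqrt\De\}$, which for $a=0$ is the photon sphere. For $0<\delta\le1$ we set
\[
\NN_\delta=\big\{r\ge r_++\delta,\ \ |\TT|\ge2|a|\sqrt\De+\delta\big\},
\]
\[
\Mor_\delta[\psi]=\int_{\MM(0,\infty)}\Big(\frac{|\Rhat\psi|^2}{r^2}+\frac{\De}{r^6}|\psi|^2+\mathbf 1_{\NN_\delta}\Big(\frac{|T\psi|^2}{r^2}+\frac{|\nabla_{\Sp^2}\psi|^2}{r^3}\Big)\Big)r^2\,d\tau\,dr\,d\Sp .
\]

\begin{theorem}\label{thm:main}
Let $a^2+Q^2\le1$. Let $\psi$ solve $\square_\g\psi=0$ in $\MM(0,\infty)$, with smooth compactly supported data on $\Sigma_0$, whose support may meet the horizon. Then
\begin{align}
\sup_{\tau\ge0}\Ed[\psi](\tau)+\int_{\mathcal H^+\cap\{\tau\ge0\}}|\That\psi|^2\,d\tau\,d\Sp&\le C\,E[\psi](0),\label{eq:main1}\\
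\Mor_\delta[\psi]&\le C_\delta\,E[\psi](0),\label{eq:main2}\\
E[\psi](\tau)&\le C\big(1+\min\{\tau,\kappa^{-1}\}\big)^2E[\psi](0),\label{eq:main3}
\end{align}
where $C$ is an absolute constant and $C_\delta$ depends only on $\delta$.
\end{theorem}

The estimates extend by density to the completion of such data in the norm $E^{1/2}$. Commuting with $T$, $Z$ and $\OO$ gives their higher order versions, in particular those for the norm $|\psi|_{\mathcal S}$ of \cite{AB,Giorgi}. For $\kappa>0$, \eqref{eq:main3} is the boundedness of the non-degenerate energy, with an explicit dependence on the surface gravity.

\begin{proposition}\label{prop:sharp}
Let $a^2+Q^2=1$ and $|a|>1/2$. There is no constant $C$ such that $\sup_\tau E[\psi](\tau)\le CE[\psi](0)$ for all $\psi$ as above. The same is true with $\Ed$ on both sides.
\end{proposition}

We will rely on the following qualitative consequence of the boundedness and integrated decay theorems of \cite{Civin} (of \cite{DRSR} when $Q=0$), applied to $\psi$ and to its derivatives along $T$, $Z$ and $\OO$.

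\begin{theorem}[\cite{Civin}]\label{thm:civin}
If $a^2+Q^2<1$ and $\psi$ is as in Theorem \ref{thm:main}, then $\sup_\tau E[\psi](\tau)<\infty$. Moreover, for every $R$, the function $\psi$ and its first derivatives in the coordinates $(\tau,r,\theta,\phi)$ are square integrable on $\MM(0,\infty)\cap\{r\le R\}$.
\end{theorem}

\subsection{The relevant vectorfields}

Let $\QQ[\psi]$ be the energy-momentum tensor, $n$ the future unit normal to $\Sigma_\tau$, and $E^X(\tau)=\int_{\Sigma_\tau}\QQ(X,n)$. For $P\psi=0$, the divergence theorem gives
\begin{equation}\label{eq:div}
E^X(\tau_2)+\text{(flux through $\mathcal H^+$)}+\int_{\MM(\tau_1,\tau_2)}\mathcal E^X\,d\tau\,dr\,d\Sp=E^X(\tau_1).
\end{equation}
The flux is non-negative if $X$ is future causal on $\mathcal H^+$. In coordinates in which the volume form is $|q|^2$ times a fixed density, $\mathcal E^X$ is computed from $|q|^2\g^{-1}=\De\Lb\otimes\Lb-\Lb\otimes\KK-\KK\otimes\Lb+O$, where the symbol $O$ of $\OO$ is independent of $r$. One finds
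\begin{equation}\label{eq:bulks}
\mathcal E^{T+\varpi(r)Z}=\varpi'\Re\big(\De\pr_r\psi\,\overline{Z\psi}\big),\qquad
\mathcal E^{\Lb}=\tfrac12\De'|\Lb\psi|^2-2r\Re\big(T\psi\,\overline{\Lb\psi}\big).
\end{equation}
The multiplier $n$ and Gr\"onwall's inequality give, for $P\psi=F$ and $0\le\tau-s\le2$,
\begin{equation}\label{eq:local}
E[\psi](\tau)\les E[\psi](s)+\|F\|^2_{L^2(\MM(s,\tau))}.
\end{equation}
By Hardy's inequality, $E[\psi](\tau)$ also controls $\int_{\Sigma_\tau}|\psi|^2dr\,d\Sp$.

We fix a large absolute constant $R_0$, and set
\[
R_1=3R_0,\qquad \An=\{R_0\le r\le2R_0\}\subset\NN_1 .
\]
Let $\vartheta(r)$ be a cutoff equal to $0$ for $r\le R_0$ and to $1$ for $r\ge2R_0$. The vectorfield
\[
T_\vartheta=T+(1-\vartheta)\frac{a}{r_+^2+a^2}Z
\]
is Killing outside $\An$ and equals $\That$ on $\mathcal H^+$. It need not be timelike, but it satisfies the following.

\begin{lemma}\label{lem:energies}
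We have $E^{\That}\sim\Ed$, $E^{\That+\zeta\Lb}\sim E$, $|E^{T_\vartheta}|\les\Ed$, and
\begin{equation}\label{eq:Ttheta}
c\,\Ed(\tau)\le E^{T_\vartheta}(\tau)+C\int_{\Sigma_\tau\cap\{r\le R_1\}}|aZ\psi|^2\,dr\,d\Sp .
\end{equation}
\end{lemma}
\begin{proof}
For $r\ge R_0$ both $T$ and $\That$ are uniformly timelike, so it suffices to consider $r\le R_1$. There $\QQ(L,n)\sim|L\psi|^2+|\nabla\psi|^2$ and $\QQ(\Lb,n)\sim|\Lb\psi|^2+|\nabla\psi|^2$, where $\nabla$ is the gradient along the plane orthogonal to $L,\Lb$. Since $2\KK=L+\De\Lb$, we get $\QQ(\That,n)\sim|\KK\psi|^2+\De|\Lb\psi|^2+|\nabla\psi|^2$. This is comparable to the density of $\Ed$, because $\KK$ and that plane span the tangent space of $\{r=\text{const}\}$. The first two claims follow.

Next, $T_\vartheta-\That=O(x)\,aZ$, and $\QQ(Z,n)=\Re(Z\psi\,\overline{n\psi})$ because $Z$ is tangent to $\Sigma_\tau$. By \eqref{eq:Delta}, $x^2|n\psi|^2$ is bounded by the density of $\Ed$. We conclude by Cauchy-Schwarz.
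\end{proof}

The far region is handled by a standard estimate, see \cite{Alinhac,MT}. Let $\widetilde\g$ be a stationary metric on $\mathbb R^{1+3}$ obtained by interpolating between Minkowski, for $r\le R_0/2$, and $\g$, for $r\ge R_0$.

\begin{lemma}\label{lem:far}
If $\square_{\widetilde\g}w=G$, with compactly supported data and $G$ supported in $\{r\le R_1\}$, then
\[
\sup_{t\ge0}\|\pr w(t)\|^2_{L^2}+\int_0^\infty\!\!\int_{\mathbb R^3}\frac{|\pr w|^2}{(1+r)^{3/2}}+\frac{|\nabla_{\Sp^2}w|^2}{r^2(1+r)}+\frac{|w|^2}{(1+r)^{7/2}}\les\|\pr w(0)\|_{L^2}^2+\|G\|^2_{L^2}.
\]
\end{lemma}
\begin{proof}
In Minkowski space, the multiplier $b(r)(\pr_r+r^{-1})$ with $b=1-(1+r)^{-1/2}$ has bulk
\[
\frac{b'}2\big(|\pr_tw|^2+|\pr_rw|^2\big)+\Big(\frac br-\frac{b'}2\Big)\frac{|\nabla_{\Sp^2}w|^2}{r^2}-\frac{b''}{2r}|w|^2,
\]
which dominates the integrand above. For $\widetilde\g$ there is an error $O(r^{-2})|\pr w|^2+O(r^{-4})|w|^2$ supported in $r\ge R_0/2$, which is absorbed for large $R_0$. The boundary terms are bounded by the coercive $\pr_t$-energy and Hardy's inequality, and the source terms by Cauchy-Schwarz.
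\end{proof}

\subsection{Separation of variables}

From here until Section \ref{sec:limit} we assume $\kappa>0$. For $\om\in\mathbb R$ and $m\in\mathbb Z$, let $S_{m\ell}(a\om,\theta)e^{im\varphi}$ be the orthonormal eigenfunctions of the operator induced by $-\OO$ on functions proportional to $e^{-i\om t+im\varphi}$. Their eigenvalues are
\begin{equation}\label{eq:lambda}
\la=\int_{\Sp^2}|\pr_\theta S_{m\ell}|^2+\Big(\frac m{\sin\theta}-a\om\sin\theta\Big)^2|S_{m\ell}|^2 .
\end{equation}
Since $(m/\sin\theta-a\om\sin\theta)^2=(m-a\om)^2+m^2\cot^2\theta-a^2\om^2\cos^2\theta$, we have
\begin{equation}\label{eq:adm}
\la\ge0,\qquad\text{and}\qquad \la\ge(m-a\om)^2\ \text{ if }|m|>|a\om| .
\end{equation}
We write $\nu=\sqrt\la$ and $\Lambda^2=\om^2+m^2+\la$. Observe that $|m|\le\nu+|\om|$.

A prime denotes $d/dr$ and \textbf{a dot denotes $\De\,d/dr$}. The equation $P\Psi=F$ separates into
\begin{equation}\label{eq:ode}
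(\dot u)'+\frac V\De u=f,\qquad V=K^2-\la\De,\qquad K=(r^2+a^2)\om-am .
\end{equation}
Let $k=K(r_+)$. We discard the null set of frequencies with $\om k=0$. By complex conjugation we may assume $\om>0$ in all estimates at fixed frequency. The frequency is then \textit{superradiant} if $k<0$.

Let $u_H$, $u_I$ be the solutions with $f=0$ such that
\[
u_H=x^{-ik/\kappa}(1+O(x))\ \text{ as }r\to r_+,\qquad u_I=e^{i\om r}r^{2i\om-1}(1+O(r^{-1}))\ \text{ as }r\to\infty .
\]
The function $x^{ik/\kappa}u_H$ is analytic at $r_+$. The function $u_I$ is holomorphic in $\Re r>r_+$, and its expansion holds, with derivatives, for $0\le\arg r\le\pi/2$, see \cite[Chapter 7]{Olver}. Their Wronskian is the constant $W=u_H\dot u_I-\dot u_Hu_I$.

We will use the quantities
\[
J=\Im(\dot u\bar u),\qquad \Pi=\Re(\dot u\bar u),\qquad e=|\dot u|^2+V|u|^2,
\]
the last of which is Sonin's classical energy. They satisfy
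\begin{equation}\label{eq:currents}
J'=\Im(f\bar u),\qquad \Pi'=\frac{|\dot u|^2-V|u|^2}\De+\Re(f\bar u),\qquad e'=V'|u|^2+2\Re(f\overline{\dot u}).
\end{equation}
In particular $J[u_H]=-k$ and $J[u_I]=\om$, so $u_H$ and $u_I$ have no zeros on $(r_+,\infty)$.

For $f\in L^2(dr)$ supported in $r\le R_1$, we call a solution \textit{outgoing} if $u=c_Iu_I$ for $r\ge R_1$, and $(u,\dot u)=c_H(u_H,\dot u_H)+o(1)$ as $r\to r_+$. Integrating $J'$, and the derivatives of the Wronskians of $u$ with $u_I$ and $u_H$, we then obtain
\begin{equation}\label{eq:amplitudes}
\om|c_I|^2+k|c_H|^2=\Im\int f\bar u\,dr,\qquad Wc_H=\int u_If\,dr,\qquad Wc_I=\int u_Hf\,dr .
\end{equation}

\subsection{The potential and the trapped null geodesics}\label{sec:potential}

We have $V(r_+)=k^2>0$ and $V'''=24\om^2r>0$. Hence $\{r>r_+:V'<0\}$ is empty or a bounded interval $(r_a,r_b)$; in the first case we set $r_a=r_b=r_+$. The potential increases on $[r_+,r_a]$, decreases on $[r_a,r_b]$ and increases on $[r_b,\infty)$. Consequently $\{V<0\}$ is empty or an interval $(r_1,r_2)$, the \textit{barrier}, with $r_a<r_1<r_b<r_2$.

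Double zeros of $V$ correspond to trapped null geodesics, and occur only in the photon region.

\begin{lemma}\label{lem:trapping}
On $\NN_\delta\cap\{r\le R_1\}$ we have $V^2+(V')^2\ge c_\delta\Lambda^4$.
\end{lemma}
\begin{proof}
Consider all $a^2+Q^2\le1$, all such $r$, and all real triples $(\om,m,\la)$ satisfying \eqref{eq:adm} and $\Lambda=1$. This set is compact. By homogeneity it suffices to show that $V=V'=0$ implies $|\TT|\le2|a|\sqrt\De$.

If $\la=0$, then $|m|\le|a\om|$, so $\om\neq0$ and $K/\om\ge r^2$, which contradicts $V=0$. If $\la>0$, the equations $K^2=\la\De$ and $2\om rK=\la(r-1)$ give
\[
|a||m-a\om|=\frac{\nu|\TT|}{2\sqrt\De},\qquad \frac K\om-r^2=\frac{r\TT}{r-1},
\]
where we used $\TT=2\De-r(r-1)$. If $|m|>|a\om|$, the first identity and \eqref{eq:adm} give the claim. Otherwise the second gives $0\le\TT\le2a^2(r-1)/r$, hence $2\De\ge r(r-1)$ and $\TT^2\le8a^4\De(r-1)r^{-3}\le4a^2\De$.
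\end{proof}

\section{The uniform bound on superradiance}\label{sec:super}

In this section we bound the Wronskian from below. We write $\Pi_H=\Pi[u_H]$ and $\Pi_I=\Pi[u_I]$; their signs express the monotonicity of $|u_H|$ and $|u_I|$.

At a superradiant frequency, $K=\om(r^2-r_0^2)$ for some $r_0>r_+$, so there is a barrier and $r_1<r_0<r_2$. Moreover $am=(r_0^2+a^2)\om$, so $|m|>|a\om|$ and $|m-a\om|=\om r_0^2/|a|\ge|m|/2$. By \eqref{eq:adm},
\begin{equation}\label{eq:nu}
\nu\ge\om r_0^2\ge\max\{\om,|k|\},\qquad \nu\ge\tfrac12 .
\end{equation}

\subsection{Monotonicity from infinity}

\begin{lemma}\label{lem:infinity}
At every frequency, $\Pi_I(r)\le0$ at each $r>r_+$ where $(K^2/\De)'\ge0$. This applies to $r=r_2$ and, at superradiant frequencies, to all $r\ge r_0$.
\end{lemma}
\begin{proof}
Along the complex half-line $z=r+iy$, $y\ge0$, the equation gives
\[
\frac d{dy}\Re\big(\De\,\pr_zu_I\,\bar u_I\big)=\Im\De\,|\pr_zu_I|^2+\Im\Big(\frac{K^2}\De\Big)|u_I|^2 .
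\]
Since $u_I$ decays exponentially in $y$, it is enough to show that the right hand side is non-negative. Set $\varrho=r-1$, $A=K(r)/\om$ and $D=\De(r)\le\varrho^2$. Then $K(z)/\om=A-y^2+2iry$ and $\De(z)=D-y^2+2i\varrho y$. Hence $\Im\De\ge0$, and
\[
\frac{\Im(K^2\overline\De)}{2\om^2y}=(2r-\varrho)y^4+(4r^2\varrho-2rD-2A)y^2+A(2rD-\varrho A).
\]
The hypothesis says precisely that the last term is non-negative. It implies $0\le A\le2rD/\varrho\le2r\varrho$, so the coefficient of $y^2$ is at least $4r^2\varrho-2r\varrho^2-4r\varrho=2r\varrho^2>0$. This proves the first claim.

At $r_2$ we have $(K^2/\De)'=V'/\De\ge0$. For $r>r_0$ we have $2K'/K\ge2/(r-r_0)\ge\De'/\De$.
\end{proof}

\subsection{Monotonicity from the horizon}

\begin{lemma}\label{lem:horizon}
At superradiant frequencies, $\Pi_H>0$ on $(r_+,r_2]$. In particular $|u_H|$ is increasing and at least $1$ there.
\end{lemma}
\begin{proof}
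On $[r_+,r_1]$ we have $K<0<K'$, so $V'=2KK'-\la\De'<0$. We claim that also $\ddot V\le0$. Using $K\le-\nu\sqrt\De$, $\De'\ge2\sqrt\De$ and $KK''<0$, we compute
\begin{align*}
(\De V')'&=2\De'KK'-\la(\De')^2+2\De\big((K')^2+KK''-\la\big)\\
&\le2\De\big((K')^2-2\nu K'-3\nu^2\big)=2\De(K'-3\nu)(K'+\nu).
\end{align*}
This is non-positive, because $K'=2\om r\le2\nu$ by \eqref{eq:nu}.

The function $\rho=|u_H|^2$ satisfies $\dot\rho=2\Pi_H$ and the classical third order equation
\[
\dddot\rho+4V\dot\rho+2\dot V\rho=0 .
\]
It is analytic at $r_+$, and expanding in $x$ gives $\rho'(r_+)=-2V'(r_+)/(\kappa^2+4k^2)>0$. Thus $\dot\rho>0$ near the horizon. Define
\[
H=\ddot\rho^{\,2}+4V\dot\rho^{\,2}+4\dot V\rho\dot\rho,\qquad\text{so that}\qquad \dot H=8\dot V\dot\rho^{\,2}+4\ddot V\rho\dot\rho,\qquad H(r_+)=0 .
\]
Suppose $\dot\rho$ had a first zero $r_*\in(r_+,r_1]$. Then $\dot H<0$ on $(r_+,r_*)$, while $H(r_*)=\ddot\rho^{\,2}\ge0$, a contradiction. Finally, $\Pi_H$ increases on $[r_1,r_2]$ by \eqref{eq:currents}.
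\end{proof}

\subsection{The Wronskian}

For $r\le r'$ in the closed barrier, let $\Theta(r,r')=\int_r^{r'}\sqrt{|V|}\,\De^{-1}$. For a solution with $f=0$, \eqref{eq:currents} gives there
\[
\dot\Pi=|\dot u|^2+|V||u|^2\ge2\sqrt{|V|}\sqrt{\Pi^2+J^2}.
\]
We integrate this inequality, starting from the signs in Lemmas \ref{lem:infinity} and \ref{lem:horizon}. For $r\in[r_1,r_2]$,
\begin{equation}\label{eq:sinh}
-\Pi_I(r)\ge\om\sinh\big(2\Theta(r,r_2)\big),\qquad \Pi_H(r)\ge|k|\sinh\big(2\Theta(r_1,r)\big).
\end{equation}
The first bound holds whenever there is a barrier, the second at superradiant frequencies.

\begin{theorem}\label{thm:wronskian}
At every superradiant frequency, $\Theta(r_0,r_2)\ge\pi\nu/8$ and
\begin{equation}\label{eq:W}
|W|^2\ge4\om|k|\sinh^2\Theta(r_1,r_2)\ge4\om|k|\sinh^2(\pi\nu/8).
\end{equation}
Moreover, with $\sigma(r)=\int_{r_0}^r\De^{-1/2}$,
\begin{equation}\label{eq:logder}
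-\Pi_I\ge c\,\nu\sqrt\De\,|u_I|^2\qquad\text{for }0\le\sigma\le\tfrac18 .
\end{equation}
\end{theorem}

If we write $u_H=\alpha\bar u_I+\beta u_I$, the amplification factor $|\beta/\alpha|^2-1$ equals $4\om|k|/|W|^2$. It is therefore at most $\sinh^{-2}(\pi/16)$.

\begin{proof}
On $[r_0,r_2]$ we have $0\le K\le\nu\sqrt\De\le\nu(r-1)$. By \eqref{eq:nu}, $\om r^2=\om r_0^2+K\le\nu r$, and so
\[
\frac d{d\sigma}\frac K{\sqrt\De}=K'-\frac{K\De'}{2\De}\le2\om r\le2\nu .
\]
Since $K/\sqrt\De$ goes from $0$ to $\nu$, the barrier contains $\{0\le\sigma<1/2\}$, and there $|V|/\De\ge\nu^2(1-4\sigma^2)$. Hence $\Theta(r_0,r_2)\ge\nu\int_0^{1/2}\sqrt{1-4\sigma^2}\,d\sigma=\pi\nu/8$.

Taking the real part of $W/(u_Hu_I)$, we have in the barrier
\begin{equation}\label{eq:Wpoint}
|W|\ge|u_H||u_I|\Big(\frac{\Pi_H}{|u_H|^2}+\frac{|\Pi_I|}{|u_I|^2}\Big)\ge2\sqrt{\Pi_H|\Pi_I|}.
\end{equation}
Evaluating at the point where $\Theta(r_1,r)=\Theta(r,r_2)$ and using \eqref{eq:sinh} gives \eqref{eq:W}.

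Finally, let $0\le\sigma\le1/8$. As $\Pi_I\le0$ at $\sigma+1/8$ and $\De$ increases, \eqref{eq:currents} yields
\[
-\Pi_I(\sigma)\ge\sqrt{\De(\sigma)}\int_\sigma^{\sigma+1/8}\Big(|\pr_\sigma u_I|^2+\tfrac34\nu^2|u_I|^2\Big)d\sigma .
\]
The trace inequality on an interval of length $1/(16\nu)\le1/8$ gives \eqref{eq:logder}.
\end{proof}

\section{The estimates at fixed frequency}\label{sec:freq}

In this section we first bound a solution to \eqref{eq:ode} by its fluxes, and then bound the fluxes. We denote by $\|\cdot\|$ the norm of $L^2((r_+,R_1),dr)$, which controls the $L^1$ norm.

\subsection{The conditional Morawetz estimate}

\begin{proposition}\label{prop:cond}
Let $u$ solve \eqref{eq:ode}, with $f$ supported in $r\le R_1$. Assume that $u=c_Iu_I$ for $r\ge R_1$, and that $e$ has a finite limit $e_+$ at $r_+$. Set
\[
B^2=\big(1+\max\{\om/k,0\}\big)e_++\om^2|c_I|^2+\|f\|^2 .
\]
Then
\begin{equation}\label{eq:cond}
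\sup_{r_+<r\le R_1}\big(|\dot u|^2+\De|u|^2\big)\les B^2,\qquad \Lambda^2\int_{\NN_\delta\cap\{r\le2R_0\}}|u|^2dr\le C_\delta B^2 .
\end{equation}
\end{proposition}

\begin{proof}
We use the shape of $V$ described in Section \ref{sec:potential}. Observe that $|\dot u|^2\le e$ wherever $V\ge0$.

\medskip\noindent\textit{Step 1: from the horizon.} We claim that $e\les B^2$ on $(r_+,r_1]$, or on $(r_+,r_b]$ if there is no barrier.

Suppose $x_a:=r_a-r_+>0$. Then $0<V'(r_+)\le4\om r_+k$, so $k>0$. At $r=r_a$ we have $V'=0$ and $V''\le0$. Eliminating $\la$ gives $2\om r^2(r-1)\le K\le k+2\om rx$, and hence $2\om r_ax_a^2\le k$. Since $V$ is concave on $[r_+,r_a]$,
\[
\frac{V(r_a)}{k^2}\le1+\frac{4\om r_+x_a}k\le1+\frac2{x_a}.
\]
Distinguishing $x_a\le1$ from $x_a\ge1$, we also get $V(r_a)/k^2\les1+\om/k$. On $[r_+,r_a]$,
\[
\Big(\frac eV\Big)'=-\frac{V'|\dot u|^2}{V^2}+\frac{2\Re(f\overline{\dot u})}V\le\frac{2|f|}k\sqrt{\frac eV}.
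\]
Therefore, on this interval,
\[
\sqrt e\le\frac{\sqrt{V(r_a)}}k\Big(\sqrt{e_+}+\int_{r_+}^{r_a}|f|\Big)\les B,
\]
where the factor $x_a^{-1/2}$ is compensated by $\int_{r_+}^{r_a}|f|\le x_a^{1/2}\|f\|$. Beyond $r_a$, as long as $V'\le0\le V$, we have $e'\le2|f|\sqrt e$. This proves the claim.

\medskip\noindent\textit{Step 2: inside the barrier.} Let $r_1<r'\le r_2$, and let $N$ be the maximum of $|\dot u|$ on $[r_1,r']$, attained at $r_*$. After multiplying $u$ and $f$ by a phase, $\dot u(r_*)=N$. The function $p=\Re u$ satisfies $(\dot p)'=|V|p/\De+\Re f$.

If $p(r_*)<0$, we move to the left until $\dot p$ vanishes or we reach $r_1$. Along the way $p<0$, so $N\le|\dot u(r_1)|+\|f\|_{L^1}$. If $p(r_*)\ge0$, we move to the right in the same way, and $p$ stays non-negative. By Step 1 we conclude that
\begin{equation}\label{eq:alternative}
N\les B,\qquad\text{or}\qquad p(r')\ge0\ \text{ and }\ N\le\dot p(r')+\|f\|_{L^1}.
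\end{equation}

\medskip\noindent\textit{Step 3: the bound $|\dot u|\les B$ for $r\le R_1$.} Fix $\eta=(81R_1^2+2)^{-2}$. There are three cases.

\smallskip\noindent\textit{(i) $\om^2\ge\eta\max\{\la,1/4\}$.} Here $1+\Lambda\les\om$, so $V/\om^2$ is a monic quartic with bounded coefficients. For $r\ge R_1$ the function $v=\sqrt\De\,u$ solves $v''+Uv=0$, where $U=(V+\kappa^2/4)/\De^2$. There is an absolute constant $R_2\ge R_1$ such that, for $r\ge R_2$,
\[
V>0,\qquad V'>0,\qquad U\sim\om^2,\qquad |U'|\les\om^2r^{-2}.
\]
Gr\"onwall's inequality from infinity gives $|v'|^2+U|v|^2\les\om^2|c_I|^2$ at $R_2$, and so $e(R_2)\les B^2$. Where $V\ge0$ and $V'\ge0$ we have $e'\ge-2|f|\sqrt e$. Thus $e\les B^2$ on $[r_2,R_2]$, or on $[r_b,R_2]$ if there is no barrier. We conclude by Step 1 and by \eqref{eq:alternative} with $r'=r_2$.

\smallskip\noindent\textit{(ii) $\la\ge1/4$ and $\om^2<\eta\la$.} On $[R_1,9R_1]$ we have $|K|\le(r^2+2)\om+\nu\le2\nu$, so $V\le-\la\De/2$. This interval lies in the barrier, and $2\Theta(R_1,r_2)\ge\sqrt2\,\nu\log9>1$. By \eqref{eq:sinh}, at $R_1$ we have $\dot u=(-\alpha+i\beta)u$ with $\alpha\ge|\beta|$. We apply \eqref{eq:alternative} with $r'=R_1$. In the second alternative,
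\[
\dot p(R_1)=-\alpha p-\beta\Im u\le|\beta||u|\le N/\sqrt2,
\]
so $N\les B$ in either alternative.

\smallskip\noindent\textit{(iii) $\la<1/4$ and $\om^2<\eta/4$.} Now $|m|<1$, so $m=0$. By \eqref{eq:lambda} and the min-max principle, $\ell(\ell+1)\le\la\le\ell(\ell+1)+a^2\om^2$, and hence $\la\le a^2\om^2$. It follows that $V\ge\om^2$ and $|V'|\les\om^2$ for $r\le R_1$. Then $e'\le Ce+2|f|\sqrt e$, and $e\les B^2$ by Gr\"onwall.

\medskip\noindent\textit{Step 4: the zero-th order term.} We claim that $|u(R_1)|\les B$.

In cases (i) and (ii), $\om^2+\la\gtrsim1$. The coefficients of $r^4$ and $r$ in $V$ are $\om^2$ and $2\la$. By equivalence of norms on quartic polynomials, $\int_{R_0}^{R_1}|V|\gtrsim1$. As $V$ changes sign at most twice, there is a subinterval $I$ on which it has a sign and $\int_I|V|/\De\gtrsim1$. Integrating \eqref{eq:ode} gives $|\int_IVu/\De|\les B$, and $|u-u(R_1)|\les B$ on $I$ by Step 3. The claim follows.

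In case (iii), let $\gamma=\sqrt{r^2+a^2}$, $v=\gamma u_I$ and $\pr_*=\De\gamma^{-2}\pr_r$. Then
\[
\pr_*^2v+(\om^2-U_0)v=0,\qquad U_0=\frac{\la\De}{\gamma^4}+\frac{\pr_*^2\gamma}\gamma,\qquad \frac{\pr_*^2\gamma}{\gamma}=\frac2{r^3}+O(r^{-4}).
\]
For $r\ge R_1$, with $R_0$ large, $U_0$ is decreasing and $0\le U_0\le(3/5)^2r^{-2}$. The quantity $|\pr_*v-i\om v|^2-U_0|v|^2$ has derivative $-(\pr_*U_0)|v|^2\ge0$ and tends to zero. It is therefore non-positive, which gives $|\Re(\pr_*v/v)|\le3/(5r)$. Since $\pr_*\gamma/\gamma\ge4/(5r)$, we obtain $|u(R_1)|\les|\dot u(R_1)|\les B$.

By \eqref{eq:Delta} we have $\int_r^\infty\De^{-1}\le\De^{-1/2}$. Integrating $u'=\dot u/\De$ from $R_1$ completes the first bound in \eqref{eq:cond}.

\medskip\noindent\textit{Step 5: away from trapping.} Let $b$ be a real function supported in $[r_++\delta/2,R_1]$. We integrate $(b\De\Pi)'$ and $(be)'$, and use \eqref{eq:currents} and the first bound in \eqref{eq:cond}. This gives
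\[
\Big|\int bV|u|^2\Big|\le C_\delta\|b\|_{C^1}B^2,\qquad \Big|\int bV'|u|^2\Big|\le C_\delta\|b\|_{C^2}B^2,
\]
where the second bound uses the first with $b'$ in place of $b$. Let $\chi\ge0$ be a cutoff equal to $1$ on $\NN_\delta\cap\{r\le2R_0\}$ and supported in $\NN_{\delta/2}\cap\{r<R_1\}$, with $\|\chi\|_{C^2}\le C_\delta$. We take $b=\chi V/\Lambda^2$ in the first bound and $b=\chi V'/\Lambda^2$ in the second. Their sum and Lemma \ref{lem:trapping} give the second bound in \eqref{eq:cond}.
\end{proof}

\subsection{The flux estimate}

For an outgoing solution we define
\[
\FF=(|\om|+|k|)\big(|k||c_H|^2+|\om||c_I|^2\big).
\]
Since $e_+=2k^2|c_H|^2$, Proposition \ref{prop:cond} applies with $B^2\le2\FF+\|f\|^2$. To bound $\FF$ we need to know how a superradiant wave sent from the horizon is distributed in space.

\begin{lemma}\label{lem:state}
At superradiant frequencies, the function $U=\sqrt{\om|k|}\,u_I/W$ satisfies
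\[
\|U\|^2\les1+|k|^{-1/2},\qquad \int_{R_0}^{2R_0}|U|^2dr\les1 .
\]
\end{lemma}
\begin{proof}
Write $u_I=\alpha\bar u_H+\beta u_H$. Then $|W|=2|k||\alpha|$, and conservation of $J$ gives $|\beta|^2=|\alpha|^2+\om/|k|$. Hence $e_+[u_I]=|W|^2+2\om|k|$, and by \eqref{eq:W},
\[
e_+[U]\les\om|k|,\qquad |c_I[U]|\les1 .
\]
By \eqref{eq:nu}, Proposition \ref{prop:cond} applies to $U$ with $B\les\nu$. This gives the second claim, as well as
\begin{equation}\label{eq:crude}
|U|\les\nu/x\qquad\text{for } r\le R_1 .
\end{equation}
Let $x_0=r_0-r_+$. Then $|k|\le2\om r_0x_0\le2\nu x_0$ and $\om|k|\le2\nu^2x_0$. By \eqref{eq:Wpoint}, \eqref{eq:logder} and $|u_H(r_0)|\ge1$,
\begin{equation}\label{eq:Ur0}
|U(r_0)|^2\les\frac{\om|k|}{\nu^2\De(r_0)}\les\frac1{x_0+\kappa}.
\end{equation}

On $(r_+,r_0)$ we have $|k|\le|K|+2\om r_0x$, and therefore
\[
\om|k|\le\om|K|+2\nu^2x\le4\om r|K|+\la\De'=-V' .
\]
Integrating $e'=V'|U|^2$ and using the first inequality in \eqref{eq:Ur0}, we obtain
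\[
\om|k|\int_{r_+}^{r_0}|U|^2\le e_+-e(r_0)\le e_++\nu^2\De(r_0)|U(r_0)|^2\les\om|k| .
\]

On $[r_0,\infty)$, $|U|$ is non-increasing by Lemma \ref{lem:infinity}. Let $r_3$ be the radius at which $\sigma=1/8$. Since $dr/d\sigma\le r-1$, we have $r_3-r_0\les r_0-1\le x_0+\kappa$. Thus $\int_{r_0}^{r_3}|U|^2\les1$ by \eqref{eq:Ur0}.

Finally, \eqref{eq:logder} says that $\pr_\sigma\log|U|\le-c\nu$ on $[r_0,r_3]$. So $|U|^2\les e^{-c\nu/4}/x_0$ for $r\ge r_3$. Together with \eqref{eq:crude}, the remaining part of $\|U\|^2$ is bounded by a constant times
\[
\int_0^\infty\min\Big\{\frac{e^{-c\nu/4}}{x_0},\frac{\nu^2}{x^2}\Big\}dx=\frac{2\nu e^{-c\nu/8}}{\sqrt{x_0}}\les\frac{\nu^{3/2}e^{-c\nu/8}}{|k|^{1/2}}\les|k|^{-1/2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:flux}
Let $u$ be outgoing, with $f=f_0+f_1$, where $f_0$ is supported in $r\le R_1$ and $f_1$ in $\An$. With $A_0=2R_1^2+1$, we have at all frequencies
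\[
\FF\le(A_0\om+k)\Im\int f\bar u\,dr+C\big(1+|k|^{-1/2}\big)\|f_0\|^2+C\|f_1\|^2 .
\]
\end{proposition}
\begin{proof}
If $k>0$, the first term on the right is already at least $\FF$, by \eqref{eq:amplitudes}. If $k<0$, the same identity gives
\[
\FF-(A_0\om+k)\Im\int f\bar u=(A_0+1)\,\om|k||c_H|^2+2\big(|k|-R_1^2\om\big)\om|c_I|^2 .
\]
By \eqref{eq:amplitudes} we have $\om|k||c_H|^2=|\int Uf|^2$, which is controlled by Lemma \ref{lem:state}.

The last term is positive only if $|k|>R_1^2\om$, in which case $r_0>R_1$. Then $|u_H|\le|u_H(r_0)|$ on the support of $f$, by Lemma \ref{lem:horizon}. Using \eqref{eq:amplitudes} and \eqref{eq:Wpoint}, and then \eqref{eq:sinh} and \eqref{eq:logder}, we get
\[
|c_I|^2\les\frac{|u_I(r_0)|^2}{|\Pi_I(r_0)|^2}\|f\|^2\les\frac{\|f\|^2}{\om\nu}.
\]
Since $|k|\le\nu$, it follows that $|k|\om|c_I|^2\les\|f\|^2$.
\end{proof}

\section{The energy-Morawetz estimates}\label{sec:phys}

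In this section we sum over frequencies and prove Theorem \ref{thm:main}.

\subsection{The inhomogeneous equation}

We call $F=F_0+F_1$ an \textit{admissible source starting at time $s$} if $F_0,F_1$ are smooth up to the horizon and compactly supported, with
\[
\operatorname{supp}F_0\subset\MM(s,s+1)\cap\{r\le R_1\},\qquad \operatorname{supp}F_1\subset\MM(s,\infty)\cap\An .
\]
We set $\mathbb D=\|F_0\|_{L^2}+\|F_1\|_{L^2}$. Let $\Psi$ be the solution to $P\Psi=F$ which vanishes for $\tau\le s$. It solves the homogeneous equation at late times, so Theorem \ref{thm:civin} applies to it. We may then take its unitary Fourier transform in $t$ and expand in the $S_{m\ell}e^{im\varphi}$. The coefficients $u$ of $\Psi$ and $f=f_0+f_1$ of $F$ satisfy \eqref{eq:ode}, and $u$ is outgoing for almost every $\om$, see Appendix \ref{app}. Define
\[
\mathbb F=\int_{\mathbb R}\sum_{m,\ell}\FF\,d\om,\qquad
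\mathbb M_\delta^2=\int_{\{r\le R_1\}}|\Rhat\Psi|^2+\De|\Psi|^2+\int_{\NN_\delta\cap\{r\le2R_0\}}|T\Psi|^2+|\nabla_{\Sp^2}\Psi|^2 .
\]

\begin{proposition}\label{prop:inhom}
We have $\mathbb F\les\mathbb D^2$ and $\mathbb M_\delta\le C_\delta\mathbb D$. Moreover, for every $s'\ge s+1$,
\begin{equation}\label{eq:Zbound}
\|aZ\Psi\|_{L^2(\MM(s',s'+1)\cap\{r\le R_1\})}\les\mathbb D .
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{eq:lambda}, the weight $\Lambda^2$ controls $T$ and $\nabla_{\Sp^2}$. Proposition \ref{prop:cond} and Plancherel's theorem then give
\begin{equation}\label{eq:MF}
\mathbb M_\delta^2\le C_\delta(\mathbb F+\mathbb D^2).
\end{equation}

We now sum Proposition \ref{prop:flux}. Let $F_{0,m}$ be the $m$-th azimuthal component of $F_0$. Since it is supported in a unit time interval, Cauchy-Schwarz gives $\sum_\ell\|f_0\|^2\les\|F_{0,m}\|^2_{L^2}$ for \textit{every} $\om$. For fixed $m$ we have $dk=(r_+^2+a^2)d\om$, and so
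\[
\sum_m\int_{\{|k|\le1\}}|k|^{-1/2}\sum_\ell\|f_0\|^2d\om\les\|F_0\|^2_{L^2}.
\]
The factor $A_0\om+k$ is the symbol of $i\big((A_0+r_+^2+a^2)T+aZ\big)$. Therefore
\[
\mathbb F\les\mathbb D^2+|\langle F,T\Psi\rangle|+|\langle F,Z\Psi\rangle|\les\mathbb D^2+\mathbb D\,\mathbb M_1 .
\]
Here the pairings with $F_0$ are bounded by \eqref{eq:local}, and those with $F_1$ by $\An\subset\NN_1$. As $\mathbb M_1$ is finite by Theorem \ref{thm:civin}, this and \eqref{eq:MF} prove the first two claims.

To prove \eqref{eq:Zbound}, let $G$ be smooth and supported in the interior of $\MM(s',s'+1)\cap\{r\le R_1\}$. It is an admissible source starting at time $s'$. We mark with $\sharp$ the quantities associated to the corresponding solution $\Psi^\sharp$. Green's identity for \eqref{eq:ode} reads
\[
\int\big(f\,\overline{u^\sharp}-u\,\overline{f^\sharp}\big)dr=2i\big(\om\,c_I\overline{c_I^\sharp}+k\,c_H\overline{c_H^\sharp}\big).
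\]
We multiply it by $am=(r_+^2+a^2)\om-k$, which is $O(|\om|+|k|)$, and sum over frequencies:
\[
|\langle aZ\Psi,G\rangle|\le|\langle F,aZ\Psi^\sharp\rangle|+C\sqrt{\mathbb F\,\mathbb F^\sharp}.
\]
The pairing with $F_0$ vanishes, since $\Psi^\sharp=0$ for $\tau\le s'$. The pairing with $F_1$ is at most $\mathbb D\,\mathbb M_1^\sharp$. By the first two claims, applied to both solutions, the right hand side is $\les\mathbb D\|G\|_{L^2}$. This proves \eqref{eq:Zbound}.
\end{proof}

\subsection{The Morawetz estimate}

Let $\psi$ be as in Theorem \ref{thm:main}, and write $E_0=E[\psi](0)$. Let $\psi_\infty$ solve $\square_{\widetilde\g}\psi_\infty=0$ with the data of $\vartheta\psi$. By Hardy's inequality, the norms of $\psi_\infty$ in Lemma \ref{lem:far} are $\les E_0$.

Let $\xi(\tau)$ be a cutoff equal to $0$ near $\{\tau\le0\}$ and to $1$ for $\tau\ge1$. Then $\Psi=\xi(\psi-\vartheta\psi_\infty)$ solves $P\Psi=F_0+F_1$, with
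\[
F_0=[P,\xi](\psi-\vartheta\psi_\infty),\qquad F_1=-\xi\,[P,\vartheta]\psi_\infty .
\]
The data of $\psi-\vartheta\psi_\infty$ vanish for $r\ge2R_0$. By finite speed of propagation, $F_0$ is supported in $\MM(0,1)\cap\{r\le R_1\}$. By \eqref{eq:local} and Lemma \ref{lem:far}, $\mathbb D^2\les E_0$. Cutting off $F_1$ after an arbitrary late time makes the source admissible and does not change $\Psi$ before that time. Hence the bounds on $\mathbb M_\delta$ and $aZ\Psi$ in Proposition \ref{prop:inhom} hold for $\Psi$.

We have $\psi=\Psi+\vartheta\psi_\infty$ for $\tau\ge1$, and we use \eqref{eq:local} for $\tau\le1$. This proves the part of \eqref{eq:main2} in $\{r\le2R_0\}$, and also
\begin{equation}\label{eq:Zpsi}
\|aZ\psi\|^2_{L^2(\MM(s,s+1)\cap\{r\le R_1\})}\les E_0\qquad\text{for all }s\ge1 .
\end{equation}
Finally, $\square_{\widetilde\g}(\vartheta\psi)$ is supported in $\An$, where $\psi$ and all its first derivatives are now controlled. Lemma \ref{lem:far} applied to $\vartheta\psi$ completes the proof of \eqref{eq:main2}.

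\subsection{The energy estimate}

By \eqref{eq:bulks}, $\mathcal E^{T_\vartheta}$ is supported in $\An$ and is bounded by $|\Rhat\psi||Z\psi|$. Hence \eqref{eq:div} and \eqref{eq:main2} give
\begin{equation}\label{eq:Tthetabound}
E^{T_\vartheta}(\tau)+c\int_{\mathcal H^+\cap\MM(0,\tau)}|\That\psi|^2\le CE_0 .
\end{equation}
We integrate \eqref{eq:Ttheta} in time and use \eqref{eq:Zpsi}, to obtain
\[
\int_s^{s+1}\Ed(\tau)\,d\tau\les E_0\qquad\text{for all }s\ge1 .
\]
Again by \eqref{eq:bulks}, $\int_{\Sigma_\tau}|\mathcal E^{\That}|\les\Ed(\tau)$. Gr\"onwall's inequality then gives $\Ed(s+1)\les\Ed(\tau)$ for $\tau\in[s,s+1]$. Averaging in $\tau$, and using \eqref{eq:local} for early times, we get $\sup_\tau\Ed\les E_0$. The flux bound in \eqref{eq:main1} follows from \eqref{eq:Tthetabound} and $|E^{T_\vartheta}|\les\Ed$.

\subsection{The extremal limit}\label{sec:limit}

Let now $a^2+Q^2=1$, and let $\psi$ be as in Theorem \ref{thm:main}. Set $(a_j,Q_j)=(1-1/j)(a,Q)$, and regard all the metrics on $\{r\ge1\}$ in the coordinates $(\tau,r,\theta,\phi)$. The horizon radii $r_{+,j}$ decrease to $1$. Let $\psi_j$ solve $P_j\psi_j=0$ in $\{r\ge r_{+,j}\}$, with the restriction of the data $(\psi,T\psi)|_{\Sigma_0}$. Its initial energy is at most $E_0$.

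The difference $\psi_j-\psi$ has zero data and satisfies $P_j(\psi_j-\psi)=(P-P_j)\psi$. On a bounded time interval $\psi$ is smooth and compactly supported, so the right hand side tends to zero in $L^2$. By \eqref{eq:local} and Hardy's inequality, $\psi_j\to\psi$ together with first derivatives in $L^2$, on compact subsets of $\{r>1\}$ and of each $\Sigma_\tau\cap\{r>1\}$.

For large $j$, the set $\NN_\delta$ of $\g$ is contained in the set $\NN_{\delta/2}$ of $\g_j$. Since the constants do not depend on $j$, the bounds on $\Ed$ and $\Mor_\delta$ pass to the limit on compact sets, and then globally by monotone convergence. The flux bound follows from \eqref{eq:Tthetabound} as before. This proves \eqref{eq:main1} and \eqref{eq:main2} for all $a^2+Q^2\le1$.

\subsection{The non-degenerate energy}

For any $\kappa\ge0$, let $X(\tau)=E^{\zeta\Lb}(\tau)+E_0$. By Lemma \ref{lem:energies} and \eqref{eq:main1},
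\[
E[\psi](\tau)\les X(\tau)\sim E_0+\int_{\Sigma_\tau\cap\{r\le3\}}|\Lb\psi|^2 .
\]
We apply \eqref{eq:div} to the causal vectorfield $\zeta\Lb$. For $r\le3$ we use \eqref{eq:bulks} and $\De'\ge\kappa$, and for $3\le r\le4$ the bulk is bounded by the density of $\Ed$. This gives
\[
\frac{dX}{d\tau}\le-c\kappa X+C\sqrt{XE_0}.
\]
Integrating, $\sqrt{X(\tau)}\les(1+\min\{\tau,\kappa^{-1}\})\sqrt{E_0}$. This is \eqref{eq:main3}, and the proof of Theorem \ref{thm:main} is complete. \qed

\section{The necessity of the degeneracy}\label{sec:sharp}

In this section we prove Proposition \ref{prop:sharp}, using the Gaussian beams of Sbierski \cite{Sbierski}. His result gives the following in our setting. Let $\gamma$ be a compact segment of a future null geodesic in $\{r>r_+\}$, going from $\Sigma_0$ to $\Sigma_\tau$. Let $\mathcal U$ be a neighborhood of $\gamma$, and let $N$ be a future timelike vectorfield, smooth up to the horizon. Then there are smooth solutions, with data compactly supported in $\mathcal U$, whose $N$-energy on $\Sigma_0$ equals $-\g(N,\gamma')$ at the initial point, and whose $N$-energy on $\Sigma_\tau\cap\mathcal U$ is arbitrarily close to $-\g(N,\gamma')$ at the final point.

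Let $a^2+Q^2=1$ and $|a|>1/2$. Consider the equatorial null geodesics with energy $\om=1$ and angular momentum $m=(1+a^2)/a$. For them $k=0$, $K=r^2-1$ and $\la=(m-a)^2=a^{-2}$. With $s$ the affine parameter,
\[
r^4\Big(\frac{dr}{ds}\Big)^2=V=(r-1)^2\big((r+1)^2-a^{-2}\big)>0\qquad\text{for all }r>1 .
\]
For each $\epsilon\in(0,1)$ there are therefore an ingoing and an outgoing segment joining $r=1+\epsilon$ and $r=5$. After a time translation, each starts on $\Sigma_0$.

Along the ingoing segment,
\[
-\g(\Lb,\gamma')=\frac{K-\sqrt V}\De=\frac\la{K+\sqrt V}\ge\frac{\la}{2(r^2-1)} .
\]
With $N=\That+\zeta\Lb$, the energy of the geodesic thus grows by a factor at least $c/\epsilon$. By Lemma \ref{lem:energies}, the ratio $E[\psi](\tau)/E[\psi](0)$ can be made arbitrarily large.

Along the outgoing segment, $-\g(\That,\gamma')=(r^2-1)/(r^2+a^2)$ also grows by a factor at least $c/\epsilon$. We take $\mathcal U$ with closure in $\{r>1\}$, and $N$ equal to $\That$ on $\mathcal U$. By Lemma \ref{lem:energies}, the ratio $\Ed[\psi](\tau)/\Ed[\psi](0)$ can be made arbitrarily large. \qed

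\appendix

\section{The outgoing conditions}\label{app}

Let $\kappa>0$, and let $\Psi$ be the solution with an admissible source starting at time $s$. We show that its coefficients $u$ are outgoing for almost every $\om$; compare \cite{DRSR}.

Let $\widetilde u$ be the coefficient taken with respect to $(\tau,\phi)$. Then $u=e^{i\beta(r)}\widetilde u$, where $\De\beta'=-K+\om\De$ for $r\le3$. In particular $e^{i\beta}/u_H$ has a limit of modulus one at $r_+$. By Theorem \ref{thm:civin}, $\widetilde u\in H^1(r_+,R_1)$ for almost every $\om$, so $\widetilde u$ is continuous up to $r_+$. Equation \eqref{eq:ode} expresses $(\De\widetilde u')'$ through $f$, $\widetilde u$ and $\widetilde u'$ with bounded coefficients. Hence $\De\widetilde u'$ has a limit at $r_+$, which must vanish since $\widetilde u'\in L^2$. This is the condition at the horizon.

For $r\ge R_1$, write $u=c_Iu_I+\tilde c\,\bar u_I$. The coefficients are given by Wronskians at $R_1$, so they are locally integrable in $\om\neq0$. Fix $m,\ell$ and $b\in C_c^\infty(\mathbb R\setminus\{0\})$, and let $r_\star=r+2\log r$. By the asymptotics of $u_I$ and the Riemann-Lebesgue lemma,
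\[
\lim_{r\to\infty}\int re^{i\om r_\star}u\,\bar b\,d\om=\int\tilde c\,\bar b\,d\om .
\]
Let $G$ be the function on $\mathbb R\times\Sp^2$ with Fourier transform $b(\om)S_{m\ell}e^{im\varphi}$. It decays rapidly in time, because $S_{m\ell}$ can be chosen smooth in $\om$. By Plancherel, the integral on the left equals
\[
r\int_s^\infty\!\!\int_{\Sp^2}\Psi(t,r,\cdot)\,\overline{G(t+r_\star,\cdot)}\,d\Sp\,dt .
\]
Since $\|\Psi(t,r,\cdot)\|^2_{L^2(\Sp^2)}\les\sup_\tau E[\Psi](\tau)<\infty$, this tends to zero. Hence $\tilde c=0$ almost everywhere. \qed

\end{document}
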